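# Plane spanning trees with prescribed degrees and plane perfect matchings in simple drawings

Claude

*Autonomous unpublished manuscript*

**Abstract.** A shooting star in a simple drawing of $K_{m,n}$ is a plane spanning tree whose degrees on one side are $(n,1,\dots,1)$. We prove that if the drawing is part of a simple drawing of $K_{m+n}$, then *every* possible degree sequence on one side is realized by a plane spanning tree. It follows that every simple drawing of $K_N$ has $\lfloor N/2\rfloor$ pairwise disjoint edges; the previous bound was $\Omega(\sqrt N)$. For arbitrary simple drawings of $K_{m,n}$, we show that a shooting star can be found in polynomial time. This answers a question of Aichholzer, García, Parada, Vogtenhuber and Weinberger.

## 1. Introduction

In a *simple drawing* of a graph on the sphere, the edges are simple arcs, and any two share at most one point, either a common endpoint or a proper crossing. A set of edges is *plane* if no two of them cross.

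### Previous results

Aichholzer, García, Parada, Vogtenhuber and Weinberger [1] proved that every simple drawing of $K_{m,n}$ contains, for every vertex $r$, a *shooting star rooted at $r$*: a plane spanning tree containing all edges at $r$. Their construction may take exponential time. They gave polynomial algorithms for outer and monotone drawings, and asked whether a plane spanning tree can always be found in polynomial time.

Trees with evenly spread degrees would give large plane matchings, which were not known to exist even in complete graphs. Rafla's conjecture [12] on plane Hamiltonian cycles predicts $\lfloor N/2\rfloor$ pairwise disjoint edges in every simple drawing of $K_N$. After a sequence of improvements, including [10, 14, 6, 13], the best bound I know of is $\Omega(\sqrt N)$, due to Aichholzer, García, Tejel, Vogtenhuber and Weinberger [2]. The value $\lfloor N/2\rfloor$ was known for special classes, such as separable drawings [3].

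### New results

Call a simple drawing of $K_{m,n}$ *extendable* if it is part of a simple drawing of $K_{m+n}$. Examples are straight-line drawings in general position, monotone drawings [9], and separable and crossing-minimal drawings [3].

**Theorem 1.** Consider an extendable simple drawing of $K_{m,n}$ with classes $R$ and $B$, where $|R|=m$ and $|B|=n$.

- (a) For all positive integers $(d_u)_{u\in R}$ with sum $m+n-1$, there is a plane spanning tree in which each $u\in R$ has degree $d_u$.
- (b) There are at least $\binom{m+n-2}{m-1}$ plane spanning trees. This is best possible for all $m,n$.
- (c) If $m=n$, there is a plane perfect matching.

The condition in (a) is necessary. Applying (c) to any two disjoint sets of $\lfloor N/2\rfloor$ vertices gives the following.

**Corollary 2.** Every simple drawing of $K_N$ contains $\lfloor N/2\rfloor$ pairwise disjoint edges.

Not every simple drawing of $K_{m,n}$ is extendable (see [5]), and I do not know whether Theorem 1 holds without that hypothesis. For arbitrary simple drawings, we strengthen the theorem of [1] by solving the open problem posed there.

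**Theorem 3.** Given any simple drawing of $K_{m,n}$ (by its planarization), a vertex $r$, and rational edge weights, a minimum-weight shooting star rooted at $r$ can be computed in polynomial time.

Theorem 1 rests on a topological statement. For a plane edge set $Y$, let $\operatorname{lk}(Y)$ be the simplicial complex of all edge sets $S$, disjoint from $Y$, such that $Y\cup S$ is plane. A complex is *acyclic* if its reduced homology over $\mathbb F_2$ vanishes.

**Theorem 4.** Let $Y$ be a plane edge set in a simple drawing of the complete graph on $V$. If $(V,Y)$ is disconnected or has a cut vertex, then $\operatorname{lk}(Y)$ is acyclic.

The complex $\{\emptyset\}$ is not acyclic. So Theorem 4 strengthens the following theorem of García, Pilz and Tejel, which builds on work of Fulek and Ruiz-Vargas [6]. It is the only result on simple drawings needed for Theorems 1 and 4.

**Theorem 5** ([7])**.** In a simple drawing of a complete graph with at least three vertices, every inclusion-maximal plane edge set forms a 2-connected spanning subgraph.

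In Sections 3–6, $D$ is a simple drawing of a complete graph, and "edge" means an edge of $D$. As usual, we may assume that all arcs are piecewise linear and that no three edges cross at one point.

## 2. Two lemmas on complexes

Cones are acyclic, and so is the join of an acyclic complex with any complex.

Let $\mathcal K$ be a finite simplicial complex and $A$ a set of its vertices. For a simplex $S\subseteq A$, put
$$\mathcal K_S=\{\tau:\ \tau\cap A=\emptyset,\ \tau\cup S\in\mathcal K\}.$$

**Lemma 6.**

- (a) If $\mathcal K_S$ is acyclic for every nonempty simplex $S\subseteq A$, then $\mathcal K$ is acyclic if and only if $\mathcal K_\emptyset$ is.
- (b) If every simplex $S\subseteq A$, including $\emptyset$, has an acyclic link in $\mathcal K$, then $\mathcal K_\emptyset$ is acyclic.

*Proof.* (a) Filter the augmented chain complex of $\mathcal K$ by the number of vertices that a simplex has in $A$. The bottom term is the chain complex of $\mathcal K_\emptyset$. Each later quotient is a direct sum of shifted augmented chain complexes of the $\mathcal K_S$ with $S\ne\emptyset$, and so is exact.

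(b) Every $\mathcal K_S$ is acyclic, by downward induction on $|S|$: apply (a) to the link of $S$. ∎

**Lemma 7.** Let $\mathcal K=\mathcal K^1\cup\dots\cup\mathcal K^s$ with $s\ge1$. Suppose that every intersection of two or more of these subcomplexes is acyclic. Then $\mathcal K$ is acyclic if and only if every $\mathcal K^i$ is.

*Proof.* For $s>1$, let $\mathcal L=\bigcup_{i<s}\mathcal K^i$. By induction, $\mathcal L\cap\mathcal K^s$ is acyclic. The Mayer–Vietoris sequence gives $\tilde H_*(\mathcal K)\cong\tilde H_*(\mathcal L)\oplus\tilde H_*(\mathcal K^s)$. Now apply induction to $\mathcal L$. ∎

## 3. Polygons

Let $p_0p_1\dots p_k$ be a walk in $D$, with $p_0\ne p_k$, whose edges form a plane graph $H$. Let $\alpha$ be a simple arc from $p_0$ to $p_k$ that is otherwise disjoint from $H$. Suppose that a face $Q$ of $H\cup\alpha$ has as its boundary walk exactly $p_0\dots p_k$ followed by $\alpha$. We then call the open disc $Q$ a *polygon* with *base* $\alpha$.

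The walk may repeat vertices and edges. We therefore view $Q$ as the interior of an abstract closed disc, whose boundary carries distinct *positions* $0,\dots,k$ and $k$ *sides* $[i,i+1]$. Vertices of $D$ lying in $Q$ play no role.

A *diagonal* is an edge with its interior in $Q$ and both ends on the walk. It joins two positions $i<j$, and we denote it by $(i,j)$. Since two edges share at most one point, two diagonals cross exactly when their positions alternate. Let $\Delta(Q)$ be the complex of plane sets of diagonals. Cutting $Q$ along such a set, possibly empty, and keeping the piece at the base gives a *subpolygon*.

Erasing loops from the walk gives a path from $p_0$ to $p_k$ whose vertices form a subsequence of the walk. This path and $\alpha$ form a Jordan curve with $Q$ on one side. Since $H\subseteq\overline Q$, the other side is a face of $H\cup\alpha$. We call it the *exterior* $Q^{\rm ext}$; it is disjoint from $\overline Q$.

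Erasing $\alpha$ merges $Q$ and $Q^{\rm ext}$ into a face $\Phi$ of $H$. The boundary of $\Phi$ carries the positions $0,\dots,k$, and also one *outer position* for each inner vertex of the path.

**Lemma 8.** If $k\ge2$, some edge $g$ has its interior in $\Phi$ and joins two of the positions $0,\dots,k$ of $\Phi$.

*Proof.* Suppose not. The graph $H$ has at least three vertices. By Theorem 5 it extends to a 2-connected plane graph $Z$ on the same vertex set. The edges of $Z$ inside $\Phi$ cut $\Phi$ into faces of $Z$, and none of these faces visits a vertex twice.

Consider the edges of $Z$ in $\Phi$ that join one of the positions $1,\dots,k-1$ to an outer position. Number them $1,\dots,s$ in order from $p_0$ to $p_k$. Say the $\nu$th joins position $j_\nu$ to the outer position at the vertex $p_{i_\nu}$. Then $j_1\le\dots\le j_s$, and we can choose the indices so that $i_1\le\dots\le i_s$. Put $j_0=0$ and $j_{s+1}=k$.

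The two faces along the $\nu$th edge contain the positions $j_{\nu-1},\dots,j_\nu$ and $j_\nu,\dots,j_{\nu+1}$, respectively. Both also contain its outer position. Hence
$$i_\nu\notin[j_{\nu-1},j_{\nu+1}].$$
If $s\ge1$, this gives $i_1>j_2$. Inductively, $i_\nu\ge i_{\nu-1}>j_\nu$ gives $i_\nu>j_{\nu+1}$. So $i_s>k$, which is absurd.

Thus $s=0$, and one face of $Z$ contains all the positions $0,\dots,k$. The $p_i$ are then distinct, so $H$ is a path. They are all the vertices of $Z$, so this face is bounded by $H$ and the edge $p_0p_k$. That edge has the required property, a contradiction. ∎

Note that every component of $g\cap Q^{\rm ext}$ is an arc with both ends on $\alpha$.

### Pointed polygons

A polygon is *pointed* if its base is split at an *apex* $x$ into two *walls*, $p_0x$ and $p_kx$, such that:

- the apex lies on no edge, and the walls avoid the crossings of $D$;
- every edge meets each wall at most once, either at the vertex where the wall starts or in a proper crossing.

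A *lid* is an edge $h$ that meets both walls, say at $s_0\in p_0x$ and $s_1\in p_kx$. Its *window* is its closed subarc from $s_0$ to $s_1$. The window and the arc $s_0xs_1$ of the base form a Jordan curve. The closed side of this curve containing the points of the polygon near $x$ is the *triangle* $T_h$. The open complement of $T_h$ is the *cap* $C_h$. A subpolygon has the same lids, triangles and caps.

**Lemma 9.** If a pointed polygon $Q$ has no diagonal, then $\overline Q$ lies in one of its triangles.

*Proof.* If $k=1$, then $\overline Q$ is the triangle of $p_0p_1$. Otherwise take $g$ from Lemma 8. It is not a diagonal, so it meets $Q^{\rm ext}$. A component of $g\cap Q^{\rm ext}$ has both ends on the base, necessarily on different walls. So $g$ is a lid whose window runs through $Q^{\rm ext}$. Hence $C_g\subseteq Q^{\rm ext}$ and $\overline Q\subseteq T_g$. ∎

Most of our pointed polygons arise as follows. An edge $e$ crosses $\lambda$ at a point $y$, where $\lambda$ is an edge or a wall of another pointed polygon. The base of a polygon consists of a piece of $e$ and a piece of $\lambda$, each running from $y$ to a vertex, and the polygon occupies just one of the four angles at $y$.

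Push this base slightly into the polygon, keeping its ends fixed. The result is a pointed polygon with the same diagonals, which we call *pointed at $y$*. Neither $e$ nor $\lambda$ is a lid of it, and every lid meets both pieces in points other than $y$. The point $y$ is just outside the apex, so it lies in every cap.

**Lemma 10.** Let $F$ be pointed at the crossing $y$ of $e$ and $\lambda$.

- (a) The rest of $e$, from $y$ to its other end, lies in every cap of $F$.
- (b) Suppose that $\lambda$ is an edge and that $F^-$ is pointed at $y$ in the opposite angle. Then every triangle of $F$ is disjoint from every triangle of $F^-$.

*Proof.* (a) A lid already meets $e$ once, so it misses the rest of $e$. The base misses it too. Hence the rest of $e$ stays in the cap together with $y$.

(b) For the same reason, a lid of either polygon misses the base of the other. So the boundaries of the two triangles can meet only in a crossing of two distinct lids. There is at most one such crossing, and two closed curves cross an even number of times. The boundaries are therefore disjoint.

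Each boundary is joined to $y$ by a short arc avoiding the other, so each lies in the cap of the other. Hence the triangles are disjoint. ∎

## 4. Exposed polygons

A pointed polygon is *exposed* if some point of its walk lies in all its caps. For example, a straight-line polygon with a convex apex is exposed if it sticks out of the triangle $p_0xp_k$.

**Proposition 11.** If $F$ is exposed, then $\Delta(F)$ is acyclic.

*Proof.* We use induction on the number $k$ of sides. By Lemma 9, no polygon with $k=1$ is exposed.

Caps are open, so there is a point $z$ that lies in all caps and in the interior of a side $\sigma=[t,t+1]$. Call a diagonal $(i,j)$ *separating* if $i\le t<j$. Two separating diagonals are non-crossing exactly when their intervals are nested. Let $\Delta(F,\sigma)$ be the subcomplex on the separating diagonals, and use the same notation for other polygons with side $\sigma$.

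Let $A$ be the set of non-separating diagonals of such a polygon $F'$. A plane set $S\subseteq A$ cuts out a subpolygon $F'_S$ with side $\sigma$. The link of $S$ in $\Delta(F')$ has $\Delta(F'_S)$ as a join factor, and $\Delta(F')_S=\Delta(F'_S,\sigma)$. Lemma 6(b) and induction therefore give:

> (∗) If $F'$ has fewer than $k$ sides and all its subpolygons with side $\sigma$ are exposed, then $\Delta(F',\sigma)$ is acyclic.

This applies to every proper subpolygon of $F$ with side $\sigma$. By Lemma 6(a), it remains to prove that $P=\Delta(F,\sigma)$ is acyclic.

We may assume that there is no diagonal $(0,k)$, since otherwise $P$ is a cone. Write $P[i,j]$ for the subcomplex of $P$ on the diagonals with both positions in $[i,j]$.

**Step 1: a shortest virtual diagonal.**

Removing the window from a lid leaves two *tails*, one at each wall. A tail is empty if the lid meets that wall at its vertex. Call a lid a *virtual diagonal* if each nonempty tail runs inside $F$ and ends on the walk.

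Let the tail at $p_0x$ end at position $a$, and the tail at $p_kx$ at position $c$. For empty tails put $a=0$ and $c=k$, respectively; these values occur only for empty tails. The tails are disjoint, so $a<c$. We call $[a,c]$ the *interval* of the virtual diagonal.

The edge $p_0p_k$ is a virtual diagonal. Fix a virtual diagonal $h$ with $c-a$ minimal. An edge is determined by its ends, so:

> (Min) No virtual diagonal other than $h$ has its interval contained in $[a,c]$.

Let $s_0,s_1$ be the ends of the window of $h$, and let $\omega$ be the open arc $s_0xs_1$ of the base. The tails and ends of $h$ lie in $T_h$, whereas $z\in C_h$.

**Claim 1.** Suppose that $h$ crosses a diagonal or a wall of $F$ at $y$. Let $F'\subseteq F$ be pointed at $y$, with one piece of its base running along a tail of $h$. Suppose that the walk of $F'$ is a proper part of the walk of $F$ and contains $\sigma$. Then $\Delta(F',\sigma)$ is acyclic.

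*Proof.* Take a subpolygon of $F'$ with side $\sigma$. Its walk contains an end of $h$, which lies in $T_h$, and the point $z\notin T_h$. The walk avoids $\omega$, so it meets the window of $h$. By Lemma 10(a), this window lies in every cap of $F'$. The subpolygon is thus exposed, and (∗) applies. ∎

**Step 2: removing the diagonals that cross a tail.**

Suppose first that $c\le t$. Apply Lemma 6(a) to $P$, with $A$ the set of separating diagonals $(i,j)$ with $i<c$. Each of these crosses the tail ending at position $c$.

If $S\subseteq A$ is a simplex with innermost member $(i,j)$, then $P_S=P[c,j]$. This is acyclic by Claim 1, applied at the crossing of $(i,j)$ with the tail. Also $P_\emptyset=P[c,k]$ is acyclic by Claim 1, applied at $s_1$. So $P$ is acyclic. The case $t<a$ is symmetric.

Now suppose that $a\le t<c$. Let $A$ be the set of separating diagonals $(i,j)$ not contained in $[a,c]$. If $i<a$, the diagonal crosses the tail ending at $a$. It has no second point on $h$, so $j<c$. Likewise, $j>c$ implies $i>a$.

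For a simplex $S\subseteq A$ with innermost member $(i,j)$, the complex $P_S$ is therefore $P[a,j]$ or $P[i,c]$. It is acyclic by Claim 1. By Lemma 6(a), it remains to show that $P[a,c]$ is acyclic.

**Step 3: subpolygons without diagonals avoid the cap.**

Let $G$ be the part of $F$ between the tails. It is a polygon with walk $p_a\dots p_c$, whose base $\beta$ consists of the two tails and $\overline\omega$. Its diagonals are the diagonals of $F$ with both positions in $[a,c]$.

**Claim 2.** If a subpolygon $Q$ of $G$ has no diagonal, then its walk avoids the interior of $h$, and $\overline Q\cap C_h=\emptyset$.

*Proof.* Suppose that $Q$ has just one side. That side joins $p_a$ to $p_c$, so it is $h$. As a side or diagonal of $F$ it crosses no wall, so $(a,c)=(0,k)$. This is impossible, because $k\ge2$ and there is no diagonal $(0,k)$.

So Lemma 8 applies to $Q$ and gives an edge $g$. Suppose that $g\ne h$. Since $g$ is not a diagonal of $Q$, it meets $Q^{\rm ext}$. Let $g'$ be any component of $g\cap Q^{\rm ext}$.

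Both ends of $g'$ lie on $\beta$, and at most one lies on $h$. So one end lies on $\omega$, and near that end $g'$ lies in $C_h$. If the other end lies on $h$, then $g'$ cannot cross the window of $h$. In that case $g'$ stays in $C_h$, and the other end is $s_0$ or $s_1$.

In all cases, both ends of $g'$ lie on $\overline\omega$, and hence on different walls. So $g$ is a lid of $F$, and $g'$ is the interior of its window. In particular $g'$ is the only component, and the tails of $g$ run inside $Q$. Thus $g$ is a virtual diagonal with interval contained in $[a,c]$, contradicting (Min).

Hence $g=h$, and the interior of $h$ avoids the walk of $Q$. The interior of its window also avoids $\beta$, so it lies in $Q$ or in $Q^{\rm ext}$. If some tail is nonempty, the window leaves the corresponding wall into $Q^{\rm ext}$. If both tails are empty, the window cannot lie in $Q$, because $Q$ has no diagonal. So the window runs through $Q^{\rm ext}$, and $C_h\subseteq Q^{\rm ext}$. ∎

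Cut $G$ along a maximal plane set of diagonals. By Claim 2, the resulting subpolygon does not have $z$ on its boundary. So $\sigma$ has been cut off, and $G$ has a separating diagonal.

**Step 4: covering by cones.**

Call a separating diagonal of $G$ *outermost* if its interval is maximal under inclusion. The complex $P[a,c]$ is the union of the cones $P[i,j]$ over the outermost diagonals $(i,j)$.

An intersection of two or more of these cones has the form $P[i',j]$, where $e=(i,j)$ and $f=(i',j')$ are outermost and
$$a\le i<i'\le t<j<j'\le c .$$
By Lemma 7, it suffices to show that this complex is acyclic.

Let $y$ be the crossing of $e$ and $f$. Let $F'$ be the polygon pointed at $y$ with walk $p_{i'}\dots p_j$, so that $P[i',j]=\Delta(F',\sigma)$. By (∗), it suffices to show that $z$ lies in every cap of $F'$. We do this by constructing a polygon in the opposite angle at $y$ that contains $z$ and has no diagonal.

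Extend $\{e\}$ to a maximal plane set of diagonals of $G$, and let $Q_e$ be the resulting subpolygon. It has no diagonal, and $e$ is one of its sides because $e$ is outermost. Define $Q_f$ in the same way. Let $Q^*$ be the part of $G$ bounded by:

- the base $\beta$;
- the walk of $Q_e$ from position $a$ to position $i$;
- the pieces $p_iy$ of $e$ and $yp_{j'}$ of $f$;
- the walk of $Q_f$ from position $j'$ to position $c$.

A point of $Q^*\setminus Q_e$ lies on or behind a diagonal contained in $[j,c]$. A point of $Q^*\setminus Q_f$ lies on or behind a diagonal contained in $[a,i']$. Since $i'<j$, no point does both, so $Q^*\subseteq Q_e\cup Q_f$.

By Claim 2, $\overline{Q^*}$ is disjoint from $C_h$, and the interior of $h$ avoids the walks of $Q_e$ and $Q_f$. Therefore
$$F^-=Q^*\cup\omega\cup C_h$$
is a polygon. Its base is $p_iyp_{j'}$. Its walk runs from $p_i$ to $p_a$, along $h$ to $p_c$, and on to $p_{j'}$. It occupies the angle at $y$ opposite to $F'$, and it contains $z$.

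Suppose that $F^-$ has a diagonal $g$. There are two cases.

- *$g$ meets $C_h$.* Every component of $g\cap C_h$ has both ends on $\overline\omega$. As in Claim 2, $g$ is then a lid of $F$ whose tails run inside $Q^*$. This contradicts (Min).
- *$g$ avoids $C_h$.* Then $g$ runs inside $Q^*$. If both its positions are in $[a,i]$, it is a diagonal of $Q_e$. If both are in $[j',c]$, it is a diagonal of $Q_f$. Otherwise it is separating and its interval strictly contains that of $e$. Each of these is impossible.

So $F^-$ has no diagonal. By Lemma 9, $z$ lies in a triangle of $F^-$. By Lemma 10(b), $z$ lies in every cap of $F'$, as required. ∎

## 5. Proof of Theorem 4

### Connected graphs with a cut vertex

Let $(V,Y)$ be connected with a cut vertex $w$. The boundary walk of some face visits $w$ at least twice. Fix two angles of this face at $w$. Let $\mathcal K=\operatorname{lk}(Y)$, and let $A$ consist of those vertices of $\mathcal K$ that, as edges of $D$, leave $w$ through the first angle.

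For any $S\subseteq A$, some face of $Y\cup S$ contains the second angle and a part of the first. Let $uw$ and $wv$ be the edges bounding that part. We have $u\ne v$, since $w$ has degree at least two.

Push the path $uwv$ slightly into this face, keeping $u$ and $v$ fixed. It becomes the base of a pointed polygon $F$ with apex near $w$. No edge at $w$ meets this base twice, so no such edge is a lid. Hence $w$ lies in every cap. The walk of $F$ visits $w$ at the second angle, so $F$ is exposed.

Edges in different faces do not cross, so $\Delta(F)$ is a join factor of $\mathcal K_S$. By Proposition 11, every $\mathcal K_S$ is acyclic. By Lemma 6(a), so is $\mathcal K$.

### Disconnected graphs

This part is a homological version of the induction in [7]. We use induction on $|V|$ and, for fixed $V$, downward induction on $|Y|$. If $|V|=2$, the link is a point. Assume $|V|\ge3$.

*Case 1: some vertex $v$ has degree at most one.* Let $\mathcal K=\operatorname{lk}(Y)$, and let $A$ consist of its vertices that are edges not incident with $v$. Edges at $v$ do not cross one another, so each $\mathcal K_S$ is a full simplex. It is nonempty by Theorem 5. Lemma 6(a) applies.

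*Case 2: some vertex $v$ has degree two.* Write $Y=Y'\cup W_0$, where $W_0$ consists of the two edges at $v$ and $Y'$ of the others. The graph $(V\setminus\{v\},Y')$ is disconnected. Let $\mathcal K$ be the link of $Y'$ in $D$, and let $A$ consist of its vertices that are edges at $v$.

Let $W\subseteq A$ with $|W|\ge3$. Then $Y'\cup W$ has more edges than $Y$, and it is disconnected or has the cut vertex $v$. So its link is acyclic. The same holds for all supersets of $W$ in $A$. Lemma 6(b), applied to $\operatorname{lk}(Y'\cup W)$, shows that $\mathcal K_W$ is acyclic.

The complex $\mathcal K_\emptyset$ is the link of $Y'$ in $D-v$, so it is acyclic by induction. By Theorem 5,
$$\mathcal K_\emptyset=\bigcup_{W\subseteq A,\ |W|=2}\mathcal K_W .$$
An intersection of two or more members of this union is a complex $\mathcal K_W$ with $|W|\ge3$. By Lemma 7, every member is acyclic.

Thus $\mathcal K_W$ is acyclic whenever $W_0\subseteq W\subseteq A$. By Lemma 6(a), $\operatorname{lk}(Y)$ is acyclic.

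*Case 3: all degrees are at least three.* Some face $F$ of $(V,Y)$ contains a Jordan curve with vertices on both sides. The graph is not outerplanar, so some vertex $v$ is not on the boundary of $F$.

Extend $Y-v$ to a set $Y'$ that is maximal among the plane edge sets of $D-v$ avoiding $F$. The curve still has vertices on both sides, so $Y'$ is disconnected. Its link in $D-v$ is acyclic by induction. By maximality, that link is the complex of plane sets of edges with interior in $F$. This complex is a join factor of $\operatorname{lk}(Y)$, which is therefore acyclic. ∎

## 6. Proof of Theorem 1

Extend the given drawing to a simple drawing $D$ of the complete graph. For nonempty $R'\subseteq R$ and $B'\subseteq B$, let $\Delta(R',B')$ be the complex of plane sets of edges between $R'$ and $B'$.

**Lemma 12.** $\Delta(R',B')$ is acyclic.

*Proof.* Work in the complete drawing induced on $R'\cup B'$. Let $A$ be the set of edges with both ends in the same class. Every plane subset of $A$ forms a disconnected graph on $R'\cup B'$, so its link is acyclic by Theorem 4. Apply Lemma 6(b). ∎

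The next step is a degree argument in the spirit of Aharoni and Haxell [4].

**Lemma 13.** Give the vertices positive weights so that $R$ and $B$ have the same total weight. Then $K_{m,n}$ contains a plane forest with positive edge weights such that, at each vertex, the edge weights sum to the weight of that vertex.

*Proof.* Scale both totals to $1$. Let $\Pi(R',B')$ be the polytope of pairs of probability vectors supported on $R'$ and $B'$. These polytopes are the nonempty faces of $\Pi=\Pi(R,B)$.

A point of $\Delta(R,B)$ is a nonnegative weighting of a plane edge set with total weight $1$. Taking the sums at the vertices defines a continuous map $\mu:\Delta(R,B)\to\Pi$. It sends $\Delta(R',B')$ into $\Pi(R',B')$.

For each $d$-dimensional face $\Pi'=\Pi(R',B')$, we choose a $d$-chain $\gamma(\Pi')$ of $\Delta(R',B')$ over $\mathbb F_2$. For $d=0$, take the only point of that complex. For $d>0$, require
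$$\partial\gamma(\Pi')=\sum_{\Pi''\text{ a facet of }\Pi'}\gamma(\Pi'').$$
The right side is a reduced cycle, so such a chain exists by Lemma 12.

By induction on $d$, the singular chain $\mu(\gamma(\Pi'))$ represents the nonzero class of $H_d(\Pi',\partial\Pi')$. Indeed, its boundary is the sum of such chains over all facets, and so represents the fundamental class of $\partial\Pi'$. Taking $\Pi'=\Pi$ shows that the image of $\mu$ contains the interior of $\Pi$.

Hence some weighting with plane support has the prescribed sums. Take one with minimal support. If the support contained a cycle, we could alternately raise and lower the weights along this even cycle until one of them vanished. So the support is a forest. ∎

*Proof of Theorem 1.* (c) Give every vertex weight $1$. An edge of the forest at a leaf has weight $1$, so its other end is also a leaf. The forest is thus a perfect matching.

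(a) We use a perturbation familiar from transportation polytopes and triangulations of products of simplices (compare [11]). Give each vertex of $B$ weight $1$, and each $u\in R$ weight $d_u-1+1/m$. Both totals equal $n$. Let $T$ be the forest given by Lemma 13.

In each component of $T$, the two classes have equal total weight. So the number of vertices of $R$ in a component is a positive multiple of $m$. Hence $T$ is a spanning tree.

Fix $u\in R$. For an edge $ub$ of $T$, let $k_b$ be the number of vertices of $R$ in the component of $T-ub$ containing $b$. The weight of $ub$ is the weight of $B$ minus the weight of $R$ in that component. It is therefore congruent to $-k_b/m$ modulo $1$. It lies in $(0,1]$, and $0\le k_b<m$, so it equals $1-k_b/m$.

Since $\sum_b k_b=m-1$, summing over the edges at $u$ gives
$$d_u-1+\frac1m=\deg_T(u)-\frac{m-1}{m}.$$
Thus $\deg_T(u)=d_u$.

(b) There are $\binom{m+n-2}{m-1}$ sequences as in (a), and they give distinct trees. For sharpness, place $R$ and $B$ on two parallel lines and draw straight edges. This drawing is monotone, hence extendable. Its plane edge sets are the chains in the product order on $[m]\times[n]$. Exactly $\binom{m+n-2}{m-1}$ of these chains have $m+n-1$ elements. ∎

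## 7. Proof of Theorem 3

Here the drawing of $K_{m,n}$ need not be extendable. We use the following theorem of Keil, Mitchell, Pradhan and Vatshelle [8]. Given weighted polygonal arcs in a disc, each attached to its boundary and with $L$ segments in total, a maximum-weight set of pairwise disjoint arcs can be found in $O(L^3)$ time.

Say $r\in R$. Let $E_0$ be the set of edges that are not incident with $r$ and cross no edge at $r$. Remove a thin open neighborhood of the star of $r$ from the sphere. What remains is a closed disc.

Each edge of $E_0$ becomes an arc from its end in $R$ to the boundary of this disc, and different edges reach different boundary points. Two arcs intersect exactly when the edges cross or have the same end in $R$.

A set of pairwise disjoint arcs therefore has at most $m-1$ members. It has exactly $m-1$ if and only if its edges complete the star of $r$ to a shooting star. By [1], such a set exists.

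Let $w$ denote the edge weights. Give the arc of $e$ the weight $M-w(e)$, where $M>2\sum_{f}|w(f)|$. A maximum-weight disjoint set then has $m-1$ members, and it minimizes $w$ among such sets.

The arcs and the boundary of the disc form a plane graph of size $O(m^2n^2)$, which can be read off from the input. Standard planar drawing algorithms turn it, in polynomial time, into a polygonal representation with $L=O(m^2n^2)$ segments. The algorithm of [8] then finds the required shooting star. ∎
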